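\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\diam}{diam}
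\DeclareMathOperator{\Var}{Var}

\title[The ant in a four-dimensional labyrinth]{Scaling limit for the ant in a four-dimensional labyrinth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Join two particles of a large critical Poisson branching random walk in $\Z^4$ whenever they occupy adjacent sites. We show that the rescaled simple random walk on this graph converges to a new reversible diffusion on the integrated super-Brownian excursion. This diffusion is logarithmically superdiffusive at short times.
\end{abstract}

\maketitle

\section{Introduction}

De Gennes~\cite{dG} asked how a random walker, the ant in the labyrinth, moves on a large critical cluster. A complete answer consists of a time scale and a limiting process.

In high dimensions the answer is known. Ben Arous, Cabezas and Fribergh~\cite{BCF} proved that for $d>14$ the walk on the trace of a critical branching random walk converges to the Brownian motion on the integrated super-Brownian excursion (ISE), a process built by Croydon~\cite{Cr09}. For high-dimensional percolation the corresponding result is due to Blanc-Renaudie and Hutchcroft~\cite{BRH} and to Cabezas, Croydon and Fribergh~\cite{CCF}. In these cases the loops of the graph disappear in the limit and the ant lives on a tree. For planar site percolation, where loops survive, the limit was obtained in~\cite{DMMY}.

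Below dimension eight the branches of a critical branching random walk meet at all scales, and the tree no longer describes the motion. J\'arai and Nachmias~\cite{JN} showed, for the oriented model in low dimensions, that such loops change the order of the resistance. Li, Liu and Peres~\cite{LLP} found the spectral dimension of the graph induced by a component of the uniform spanning forest for all $d\ge5$, and showed that this graph is transient for $d=5$.

Dimension four is a borderline case. A branching random walk with $n$ particles has diameter of order $n^{1/4}$, and a typical particle has of order $\log n$ others next to it. The graph is thus locally much richer than $\Z^4$, while its scaling limit has zero Lebesgue measure. There is no limiting domain in which to homogenize. Nor should one expect a limiting resistance metric, which is what the methods of~\cite{BCF,Cr18} require.

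The purpose of this paper is to obtain the scaling limit of an ant in this dimension, with its exact time scale. We know of no earlier construction of the limiting process.

\subsection{The model}

Let $T$ be a uniform labelled tree on $V=\{1,\dots,n\}$, rooted at $1$. Without its labels, $T$ is a Galton--Watson tree with Poisson$(1)$ offspring conditioned to have $n$ vertices. Give each particle $i\in V$ a position $x_i\in\Z^4$, in such a way that $x_1=0$ and the increments along the edges of $T$ are independent simple random walk steps.

The \emph{contact graph} $\omega_n$ has vertex set $V$ and an edge between $i$ and $j$ whenever $|x_i-x_j|=1$. It contains $T$, so it is connected. We write $X_k\in\Z^4$ for the position of the simple random walk on $\omega_n$ after $k$ steps, and interpolate linearly between integer times. Seen on the lattice, $X$ jumps to a neighbouring site with probability proportional to the number of particles at that site.

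\subsection{Main results}

Set
\[
a_n=\frac{2}{\pi^2}\,n^{1/2}\log n,\qquad \mu_n=\frac1n\sum_{i\in V}\delta_{n^{-1/4}x_i}.
\]
Let $\bQ_n$ be the law, given the positions, of $(n^{-1/4}X_{a_nh})_{h\ge0}$ when the walk starts from a uniform particle. It is a random probability measure on $C(\R_+,\R^4)$, a space that we equip with locally uniform convergence.

\begin{theorem}\label{thm:main}
The pair $(\mu_n,\bQ_n)$ converges in distribution to $(\mu,\bQ)$. Here $\mu$ is the four-dimensional ISE, and $\bQ$ is the law of the stationary, $\mu$-reversible Markov process $\cX$ with continuous paths constructed in Theorem~\ref{thm:constr}.

In particular, if the walk starts from the root, then under the annealed law
\[
(n^{-1/4}X_{a_nh})_{h\ge0}\longrightarrow(\cX_h-\cX_0)_{h\ge0}.
\]
\end{theorem}

The proof is at the end of Section~\ref{sec:abstract}. The time scale should be compared with the scale $n^{3/2}$ of~\cite{BCF}. The logarithm in $a_n$ remains visible in the limit.

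\begin{theorem}\label{thm:msd}
Under the annealed law, as $h\downarrow0$,
\[
\bE|\cX_h-\cX_0|^2\sim\frac4{\pi^2}\,h\log\frac1h .
\]
\end{theorem}

\begin{remark}
The graph $\omega_n$ is not the trace studied in~\cite{BCF}, where each lattice edge used by $T$ has conductance one. We need both the contact graph and the Poisson law for Lemma~\ref{lem:ust} below. We expect the same limit, up to constants, for the trace and for other offspring laws, but we do not prove this.
\end{remark}

The starting point is that, given the positions, the genealogy $T$ is a uniform spanning tree of $\omega_n$. We cut this tree at random edges, short each resulting block, and multiply the remaining conductances by the probability of a cut. As the cuts are removed one by one, the Green operator of the shorted network is a martingale. We show that this martingale hardly moves before the blocks become macroscopic. At that stage the conductances are intersection local times, and they pass to the limit.

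\begin{remark}
Several ingredients have precedents. Lyons, Peres and Sun~\cite{LPS} showed that a component of the wired spanning forest is a spanning forest of the graph it induces. Li, Liu and Peres~\cite{LLP} combined this with a formula involving reciprocal cut sizes and an edge deletion identity; \eqref{eq:cut} and \eqref{eq:transl} are their analogues here. Our martingale is a version, with contraction in place of deletion, of the reverse iterative volume sampling of Derezi\'nski and Warmuth~\cite{DW}. See~\cite{KL} for the related mean projection theorem. The fragmentation is that of Aldous and Pitman~\cite{AP}.
\end{remark}

\subsection{Notations}

We write $\bP$ and $\bE$ for probability and expectation over all the randomness. The letters $c$ and $C$ stand for positive finite constants that may differ between occurrences. They may depend on fixed exponents, but never on $n$ or on the parameters $t,s,h$.

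Let $p_k(y)$ be the probability that the simple random walk on $\Z^4$ goes from $0$ to $y$ in $k$ steps, and let $p=p_1$. The distance in $T$ is $d$. For $A,B\subset V$ and $i\in V$ put
\[
I_s(A,B)=\sum_{i\in A,\,j\in B}p_s(x_i-x_j),\qquad I=I_1,\qquad D(i)=I(\{i\},V).
\]
The degree of $i$ in $\omega_n$ is $8D(i)$.

\subsection{Organization of the paper}

Section~\ref{sec:limit} describes the limit. Section~\ref{sec:abstract} states an approximation theorem for general networks and deduces Theorem~\ref{thm:main} from it. That theorem is proved in Section~\ref{sec:proof}, and its conditions are verified in Sections~\ref{sec:VGR} and~\ref{sec:C}. Section~\ref{sec:msd} proves Theorem~\ref{thm:msd}. The appendix collects the estimates on branching random walks that we use.

\section{The diffusion on the four-dimensional ISE}\label{sec:limit}

\subsection{The continuum random tree and the ISE}

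Let $\fT$ be the continuum random tree coded by twice a normalized Brownian excursion, and let $\lambda$ be its mass measure~\cite{Al93}. Given $\fT$, let $\phi:\fT\to\R^4$ be the continuous centred Gaussian field with covariance $\frac14 d_\fT(\mathrm{root},a\wedge b)\,\mathrm{Id}$, where $a\wedge b$ is the last common ancestor of $a$ and $b$. The ISE is $\mu=\lambda\circ\phi^{-1}$.

\begin{lemma}\label{lem:inj}
Almost surely, $f\mapsto f\circ\phi$ maps $L^2(\mu)$ isometrically onto $L^2(\lambda)$.
\end{lemma}

\begin{proof}
Super-Brownian motion does not hit points in dimension four (see~\cite{DIP}, or \cite[Lemma 2]{LGM}). By Fubini's theorem and scaling, $\phi(\fT)$ has zero Lebesgue measure. Sample $a$ from $\lambda$; it is almost surely a leaf. Let $b$ be its ancestor at a small distance $\epsilon$, and let $S$ be the set of points that are not strict descendants of $b$. Given $\fT$ and $a$, the vector $\phi(a)-\phi(b)$ has a density and is independent of $\phi|_S$. Hence $\phi(a)\notin\phi(S)$. Letting $\epsilon\to0$, we find that $\lambda$-almost every point is the only preimage of its image. So $\one_{S'}=\one_{\phi(S')}\circ\phi$ almost everywhere for every closed $S'\subset\fT$.
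\end{proof}

From now on we identify these two spaces.

\subsection{Markov chains on fragments}

Take a Poisson process on $\fT\times\R_+$ whose intensity is the length measure times Lebesgue measure. For $t\ge1$, cut $\fT$ at the atoms whose second coordinate is less than $t$. The components of positive mass are the \emph{fragments} at level $t$. Their masses add up to one~\cite{AP}.

Let $g_\sigma$ be the centred Gaussian density on $\R^4$ with covariance $\frac\sigma4\mathrm{Id}$. For distinct fragments $A$ and $B$ set
\[
\cI_\sigma(A,B)=\int_A\int_B g_\sigma(\phi(a)-\phi(b))\,\lambda(da)\lambda(db).
\]
We show in Proposition~\ref{prop:blocks} that there is a summable array $\cI$, the intersection local time, such that
\begin{equation}\label{eq:ilt}
\lim_{\sigma\to0}\bE\sum_{A\ne B}|\cI_\sigma(A,B)-\cI(A,B)|=0 .
\end{equation}

Consider the chain that jumps from $A$ to $B$ at rate $t\,\cI(A,B)/\lambda(A)$. Started from the masses, it makes on average at most $t\sum\cI(A,B)$ jumps per unit time, so it does not explode. For $h>0$ let $\sP^t_h$ be the operator on $L^2(\lambda)$ that averages a function over each fragment and then applies the transition operator of this chain at time $h$.

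\subsection{Definition of the diffusion}

\begin{theorem}\label{thm:constr}
Almost surely, for every $h>0$, the operators $\sP_h^t$ converge strongly as $t\to\infty$ along powers of two. The limit $(\sP_h)$ is a strongly continuous, conservative, symmetric Markov semigroup on $L^2(\mu)$, and it does not depend on the cuts.

The associated stationary process $\cX$ has a version that is locally H\"older continuous of every order less than $1/2$. It is mixing: for bounded continuous $f$ we have $\bE\Var_\mu(\sP_hf)\le C\|f\|_\infty^2/h$.
\end{theorem}

\section{Abstract approximation theorem}\label{sec:abstract}

\subsection{Setting}\label{sec:setting}

For each $n$ we are given random symmetric conductances $\cc_{ij}\ge0$ that connect $V=\{1,\dots,n\}$, a random embedding $\xi$ of $V$ in a fixed Euclidean space, and a deterministic number $N=N_n\to\infty$. Let $\cG=\sigma(\cc,\xi)$. The uniform probability on $V$ is $m$, and $\ip\cdot\cdot$ and $\|\cdot\|_q$ refer to $m$. Write
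\[
\cE(u,v)=\sum_{i<j}\cc_{ij}(u_i-u_j)(v_i-v_j),\qquad \cc(A,B)=\sum_{i\in A,\,j\in B}\cc_{ij},
\]
and $\cE(u)=\cE(u,u)$. Let $Y$ be the chain with jump rates $\cc_{ij}/m(i)$, started from $m$, and let $(P_h)$ be its semigroup.

Given $\cG$, choose a spanning tree $T$ with probability proportional to $\prod_{e\in T}\cc_e$. For $e\in T$ let $A_e$ be the component of $T-e$ of smaller mass, ties being broken by a fixed rule.

Give the edges of $T$ independent marks $U_e$, uniform on $[0,N)$. For $t\in[1,N]$, removing the edges with $U_e<t$ splits $V$ into a partition $\cP_t$, whose elements we call \emph{blocks}. The \emph{network at level $t$} has the blocks as vertices, with masses $m(A)$ and conductances
\[
\cc_t(A,B)=\frac tN\,\cc(A,B).
\]
Its energy is $\cE_t=\frac tN\cE$, restricted to functions that are constant on blocks. Let $Y^t$ be the stationary chain with rates $\cc_t(A,B)/m(A)$. Let $P_h^t$ average a function over blocks and then apply the transition operator of $Y^t$. At level $N$ we recover the original network.

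\subsection{The conditions}

Each bound below is required uniformly in $n$ and $t\in[1,N]$, for all $\epsilon,M>0$, with $C=C(\epsilon,M)$.

\begin{definition}
Condition $(V)$, on the volume of the blocks:
\[
\bP\Bigl[\max_{A\in\cP_t}m(A)>t^{-2+\epsilon}\Bigr]\le Ct^{-M}.
\]
\end{definition}

\begin{definition}
Condition $(G)$, on their geometry: $|\xi_i-\xi_j|\le N^{-1/2}$ whenever $\cc_{ij}>0$, and
\[
\bP\Bigl[\max_{A\in\cP_t}\diam\xi(A)>t^{-1/2+\epsilon}\Bigr]\le Ct^{-M}.
\]
\end{definition}

\begin{definition}
Condition $(C)$, on their contacts:
\[
\bE\sum_{A\in\cP_t}\bigl(\cc_t(A,A^c)-t^{1+\epsilon}m(A)\bigr)_+\le Ct^{-M}.
\]
\end{definition}

\begin{definition}
Condition $(R)$, on the resistance of cuts:
\[
\bE\sum_{e\in T}\frac{m(A_e)^{7/4}}{\cc(A_e,A_e^c)}\le C .
\]
\end{definition}

Roughly, $(G)$ and $(C)$ say that $Y^t$ makes jumps of size at most $t^{-1/2}$ at rate at most $t$, and $(R)$ excludes bottlenecks.

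\subsection{Statement of the theorem and application}

\begin{theorem}\label{thm:abstract}
Assume $(V)$, $(G)$, $(C)$ and $(R)$. Let $f:V\to[-1,1]$ be $\cG$-measurable, and let $\kappa=1/5000$. The following hold, with constants that do not depend on $f$.
\begin{enumerate}
\item For $h>0$ and $t\in[1,N]$, \ $\bE\|P_hf-P_h^tf\|_2\le C(1+h^{-1})t^{-\kappa}$.
\item For $h>0$, \ $\bE\Var_m(P_hf)\le C/h$.
\item For $\epsilon,M>0$ and $1/N\le h\le1$,
\[
\bP\bigl[|\xi(Y_h)-\xi(Y_0)|>h^{1/2-\epsilon}\bigr]\le Ch^M .
\]
If also $h\le2/N$, this bound holds for $\sup_{s\le h}|\xi(Y_s)-\xi(Y_0)|$.
\end{enumerate}
\end{theorem}

We apply the theorem to the branching random walk, with
\begin{equation}\label{eq:choice}
N=n^{1/2},\qquad \xi_i=n^{-1/4}x_i,\qquad \cc_{ij}=N^{-1}p(x_i-x_j).
\end{equation}
Then $\cc_t(A,B)=t\,I(A,B)/n$. The chain $Y$ leaves $i$ at rate $ND(i)$, and its jump chain is the simple random walk on $\omega_n$. Our two uses of the letter $T$ agree.

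\begin{lemma}\label{lem:ust}
Given the positions, the genealogical tree is a uniform spanning tree of $\omega_n$.
\end{lemma}

\begin{proof}
The probability of a pair $(T,x)$ is $n^{2-n}\prod_{\{i,j\}\in T}p(x_i-x_j)$.
\end{proof}

We need three more facts about the model. They are proved in Sections~\ref{sec:VGR} and~\ref{sec:C}.

\begin{proposition}\label{prop:cond}
The networks \eqref{eq:choice} satisfy $(V)$, $(G)$, $(C)$ and $(R)$.
\end{proposition}

Number the blocks $A_1,A_2,\dots$ of $\cP_t$ in the order of their least elements, and let $\nu_j$ be the image of $m|_{A_j}$ under $\xi$. In $\fT$, let $u_1$ be the root and let $u_2,u_3,\dots$ be independent samples from $\lambda$. Number the fragments $\mathfrak A_1,\mathfrak A_2,\dots$ in the order in which this sequence visits them.

\begin{proposition}\label{prop:blocks}
Fix $t\ge1$. Then \eqref{eq:ilt} holds, and in distribution
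\[
\bigl((\nu_j)_j,\ (n^{-1}I(A_j,A_l))_{j\ne l}\bigr)\longrightarrow
\bigl((\lambda|_{\mathfrak A_j}\circ\phi^{-1})_j,\ (\cI(\mathfrak A_j,\mathfrak A_l))_{j\ne l}\bigr),
\]
for the weak topology on each measure and the $\ell^1$ topology on the array. This holds jointly for two partitions, obtained from the same marks or from independent ones, together with the masses of the intersections of their blocks.
\end{proposition}

\begin{proposition}\label{prop:clock}
Let $\Phi=ND/a_n-1$. Then $\bE\|\Phi\|_4^4\le C$, and for each fixed $t$,
\[
\lim_{n\to\infty}\bE\sum_{A\in\cP_t}|\ip{\Phi}{\one_A}|=0 .
\]
\end{proposition}

\begin{proof}[Proof of Theorems~\ref{thm:constr} and~\ref{thm:main}]
Below, $f,f_0,f_1,\dots$ are continuous functions from $\R^4$ to $[-1,1]$. We view them as functions on $V$ through $\xi$, and on $\fT$ through $\phi$.

\medskip
{\it Step 1: The limit at a fixed level.}
Kill the chain at level $t$ when it is outside the first $J$ blocks. This changes $P_h^tf$, in $L^1$, by at most the mass of the other blocks plus $h$ times their total conductance. The killed chain depends continuously on finitely many masses and conductances. Therefore
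\[
\ip{f_0}{P^t_{h_1}f_1P^t_{h_2}f_2\cdots P^t_{h_k}f_k}\qquad\text{and}\qquad\|P_h^tf-P_h^{t'}f\|_2
\]
are continuous functions of the data in Proposition~\ref{prop:blocks}. (Each operator acts on everything to its right.) So they converge in distribution, jointly with $\mu_n$, to the same expressions built from $\sP^t$ and $\sP^{t'}$.

\medskip
{\it Step 2: The limiting semigroup.}
By Step 1 and Theorem~\ref{thm:abstract}(1),
\begin{equation}\label{eq:cauchy}
\bE\|\sP_h^tf-\sP_h^{t'}f\|_{L^2(\lambda)}\le C(1+h^{-1})t^{-\kappa},\qquad t\le t' .
\end{equation}
This is summable along powers of two. By Lemma~\ref{lem:inj}, a fixed countable family of functions $f$ spans a dense subspace of $L^2(\lambda)$. Hence the contractions $\sP_h^t$ converge strongly, almost surely, for all rational $h>0$. The spectral bound $\|\sP^t_h-\sP^t_{h'}\|\le|h-h'|/(h\wedge h')$ extends this to all $h>0$. Symmetry, positivity, conservativeness and the semigroup property pass to strong limits.

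The bound \eqref{eq:cauchy} also holds for two independent families of cuts. Thus two copies of $(\sP_h)$ that are independent given $(\fT,\phi)$ coincide, and $(\sP_h)$ does not depend on the cuts.

\medskip
{\it Step 3: Convergence in continuous time.}
In $\ip{f_0}{P_{h_1}f_1\cdots P_{h_k}f_k}$, replace each $P_{h_l}$ by $P^t_{h_l}$, going from left to right. Each time, the operator being replaced acts on a $\cG$-measurable function bounded by one. By Theorem~\ref{thm:abstract}(1) the mean total error is $O(t^{-\kappa})$, uniformly in $n$. With Steps 1 and 2, it follows that these quantities converge in distribution, jointly and together with $\mu_n$, to
\begin{equation}\label{eq:fdd}
\ip{f_0}{\sP_{h_1}f_1\cdots\sP_{h_k}f_k}_{L^2(\mu)} .
\end{equation}

Apply Theorem~\ref{thm:abstract}(3) to all dyadic intervals of length at least $1/N$ in a bounded time interval, using its last assertion for the shortest ones. A union bound and chaining show that the annealed laws of $\xi(Y)$ are tight, with continuous limit points. The quenched laws are then tight as random measures, and their limit points are carried by continuous paths. Such a measure is determined by countably many finite-dimensional integrals, whose joint law is given by \eqref{eq:fdd}.

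Hence the stationary process with semigroup $(\sP_h)$ almost surely has a continuous version, with law $\bQ$ say, and the quenched law of $\xi(Y)$ converges to $\bQ$ jointly with $\mu_n$. Continuity of the paths gives strong continuity of $(\sP_h)$ at $0$. Parts (2) and (3) of Theorem~\ref{thm:abstract} pass to the limit. They give the mixing bound and, by Borel--Cantelli, the H\"older continuity. This proves Theorem~\ref{thm:constr}.

\medskip
{\it Step 4: The clock.}
Let $\Phi_K$ be $\Phi$ truncated at $\pm K$. For fixed $h>0$,
\[
\bE\|P_h\Phi\|_2\le2\,\bE\|\Phi-\Phi_K\|_2+CK(1+h^{-1})t^{-\kappa}+\bE\|P_h^t\Phi\|_2 .
\]
By Proposition~\ref{prop:clock} the first term is at most $C/K$. The last tends to $0$ as $n\to\infty$, by interpolation between $L^1$ and $L^4$ for the block averages of $\Phi$. Let $n$, then $t$, then $K$ tend to infinity. Using the $L^4$ bound again we get $\bE\|P_h\Phi\|_2^2\to0$. By dominated convergence,
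\[
\bE\Bigl(\int_0^h\Phi(Y_s)\,ds\Bigr)^2=\int_0^h\!\!\int_0^h\bE\|P_{|s-s'|/2}\Phi\|_2^2\,ds\,ds'\longrightarrow0 .
\]

Let $J_h$ be the number of jumps of $Y$ up to time $h$. Its compensator is $a_n\int_0^h(1+\Phi(Y_s))\,ds$, and the difference has variance $O(a_n)$. So $J_h/a_n\to h$ in probability, and by monotonicity this is locally uniform in $h$. Realize $X$ as the position of the jump chain of $Y$. By the equicontinuity from Step 3, $n^{-1/4}X_{a_nh}-\xi(Y_h)\to0$ locally uniformly in probability. This proves that $(\mu_n,\bQ_n)\to(\mu,\bQ)$.

Finally, the law of $(x_i-x_j)_{i,j}$ is invariant under relabelling. So the annealed law of the walk started from the root is that of $X-X_0$ for the walk started from a uniform particle.
\end{proof}

\section{Proof of the abstract theorem}\label{sec:proof}

\subsection{Three estimates on a fixed network}

In this subsection the network is deterministic, and $m$ is any probability measure of full support. Let $H$ be the space of functions of mean zero, with inner product $\cE$. The Green operator is defined by $Gf\in H$ and $\cE(Gf,u)=\ip fu$ for all $u\in H$.

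The letter $F$ denotes a spanning forest with two components. Let $A_F$ be its lighter component, and set
\[
m_F=m(A_F),\qquad\psi_F=\one_{A_F}-m_F,\qquad w_F=\frac{\prod_{e\in F}\cc_e}{\sum_{T}\prod_{e\in T}\cc_e}.
\]
By the all-minors matrix-tree theorem~\cite{Ch}, the inverse of the Laplacian grounded at a vertex $o$ has as $(i,j)$ entry the sum of $w_F$ over the forests that separate both $i$ and $j$ from $o$. For $f$ of mean zero this gives $\ip f{Gf}=\sum_Fw_F\ip f{\psi_F}^2$. By polarization, for all $f$,
\begin{equation}\label{eq:green}
Gf=\sum_Fw_F\ip f{\psi_F}\psi_F .
\end{equation}
Every $v\in H$ has the form $Gf$. Therefore
\begin{equation}\label{eq:frame}
v=\sum_Fw_F\,\cE(v,\psi_F)\psi_F,\qquad\cE(v)=\sum_Fw_F\,\cE(v,\psi_F)^2 .
\end{equation}
A spanning tree with a distinguished edge is the same as a forest $F$ with an edge between its components. So, for any function $\Psi$ on sets,
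\begin{equation}\label{eq:cut}
\sum_Fw_F\Psi(A_F)=\bE\sum_{e\in T}\frac{\Psi(A_e)}{\cc(A_e,A_e^c)} .
\end{equation}
In particular, condition $(R)$ bounds the mean of
\[
W=\sum_Fw_F\,m_F^{7/4}.
\]

\begin{lemma}\label{lem:ui}
For $v\in H$ and any set $S$,
\[
\int_S|v|\,dm\le2\bigl(W\,m(S)^{1/4}\,\cE(v)\bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
We have $\int_S|\psi_F|\,dm\le2\min(m_F,m(S))\le2m_F^{7/8}m(S)^{1/8}$. Insert this in \eqref{eq:frame} and use the Cauchy--Schwarz inequality.
\end{proof}

For distinct vertices $a,b$, let $g=g_{ab}\in H$ minimize $\cE$ subject to $g(a)-g(b)=1$. Then, for every $u$,
\begin{equation}\label{eq:dipole}
\cE(u,g)=\cE(g)\,(u(a)-u(b)),\qquad\cE(g)\le\cc(\{a\},\{a\}^c).
\end{equation}
Lemma~\ref{lem:ui} gives $\|g\|_1^2\le4W\cE(g)$. When $\cE(g)$ is small we can do better.

\begin{lemma}\label{lem:dipole}
We have $\|g\|_1^2\le CW\,(W\cE(g))^{1/10}\,\cE(g)$.
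\end{lemma}

\begin{proof}
Let $r=(W\cE(g))^{1/10}$, let $g_r$ be $g$ truncated at $\pm r$, and let $S=\{|g|>r\}$. Truncation is monotone and $1$-Lipschitz, so $\cE(g_r)\le\cE(g_r,g)\le2r\cE(g)$. By Markov's inequality, $m(S)\le2(W\cE(g))^{1/2}/r=2r^4$. Since $g$ has mean zero,
\[
\|g\|_1\le\|g_r-\ip{g_r}1\|_1+2\int_S|g|\,dm .
\]
By Lemma~\ref{lem:ui}, both terms are at most $C(Wr\cE(g))^{1/2}$.
\end{proof}

The third estimate turns a weak bound into a bound in norm.

\begin{lemma}\label{lem:strong}
Let $K\ge1$ and $\theta>0$. Suppose that $W\le K$. Let $v$ be a random element of $H$ with $\bE\,\cE(v)\le K$, and with $\bE\ip fv^2\le\theta$ for every deterministic $f$ such that $|f|\le1$. Then $\bE\|v\|_1\le4K\theta^{1/16}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:ui} we may assume $\theta\le1$. Put $\beta=\theta^{1/2}$. Let $\Sigma$ be the nonnegative operator on $H$ with $\cE(u,\Sigma u)=\bE[\cE(u,v)^2]$. Let $\Pi$ be its spectral projection on $[\beta,\infty)$, and write $v'=\Pi v$ and $v''=v-v'$.

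If $|f|\le1$, then $\beta\,\cE(\Pi Gf)\le\cE(Gf,\Sigma Gf)\le\theta$. Hence $\ip f{v'}=\cE(\Pi Gf,v)\le(\beta\cE(v))^{1/2}$ for all such $f$ at once. So $\bE\|v'\|_1\le(\beta K)^{1/2}$.

Next let
\[
Ju=\sum_{F:\,m_F>\beta}w_F\,\cE(u,\psi_F)\psi_F .
\]
By \eqref{eq:frame}, $u\mapsto(\cE(u,\psi_F))_F$ is an isometry from $H$ into $\ell^2(w)$. So the squared Hilbert--Schmidt norm of $J:H\to L^2(m)$ is at most $\sum_{m_F>\beta}w_Fm_F\le W\beta^{-3/4}$. The second moment operator of $v''$ has norm at most $\beta$. Therefore $\bE\|Jv''\|_2^2\le K\beta^{1/4}$.

Finally, \eqref{eq:frame} and Cauchy--Schwarz give $\|v''-Jv''\|_1\le2(W\beta^{1/4}\cE(v))^{1/2}$. The lemma follows by adding the three bounds.
\end{proof}

\subsection{The shorting martingale}

We return to the setting of Section~\ref{sec:setting}. We let $t$ \emph{decrease} from $N$, and measure time by $\log(N/t)$. Let $\cF_t$ be generated by $\cG$ and by the edges of $T$ with $U_e\ge t$, together with their marks. Write $H_t\subset H$, $W_t$ and $g_{AB}$ for the objects of the previous subsection in the network at level $t$.

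Given $\cF_t$, the other edges of $T$ form a weighted spanning tree of the network at level $t$, and their marks are independent and uniform on $[0,t)$. Each of them is therefore revealed at rate one. By Kirchhoff's formula~\cite[Chapter 4]{LP}, an edge belongs to the tree with probability equal to its conductance times its effective resistance. So two blocks $A$ and $B$ merge at rate
\begin{equation}\label{eq:rate}
\cc_t(A,B)/\cE_t(g_{AB}).
\end{equation}

Let $\Pi_t$ be the $\cE$-orthogonal projection of $H$ on $H_t$. For a $\cG$-measurable $z\in H$ set $z_t=\frac Nt\Pi_tz$. This is the element of $H_t$ such that
\begin{equation}\label{eq:zt}
\cE_t(z_t,u)=\cE(z,u)\qquad\text{for all }u\in H_t .
\end{equation}

\begin{lemma}\label{lem:mart}
Given $\cG$, the processes $z_t$, $\cE_t(z_t)$ and $W_t$ are martingales.
\end{lemma}

\begin{proof}
Between mergers $z_t$ has derivative $z_t$. When $A$ and $B$ merge, $H_t$ loses the direction $g_{AB}$, so $z_t$ jumps by $-(z_t(A)-z_t(B))g_{AB}$. These jumps compensate the derivative, because
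\[
\sum_{\{A,B\}}\frac{\cc_t(A,B)}{\cE_t(g_{AB})}\,(z_t(A)-z_t(B))\,g_{AB}=z_t .
\]
To check this, pair both sides with $u\in H_t$ and use \eqref{eq:dipole}. Next, $\cE_t(z_t)=\cE(z,z_t)$ is linear in $z_t$. Lastly, by \eqref{eq:cut},
\[
W_t=\bE\Bigl[\sum_{e\in T}\frac Nt\one_{\{U_e<t\}}\frac{m(A_e)^{7/4}}{\cc(A_e,A_e^c)}\Bigm|\cF_t\Bigr],
\]
and the sum is a martingale for the larger filtration $\cF_t\vee\sigma(T)$.
\end{proof}

The next proposition is the heart of the proof.

\begin{proposition}\label{prop:key}
If $z\in H$ is $\cG$-measurable and $\cE(z)\le1$, then
\[
\bE\bigl[\|z_t-z\|_1\wedge1\bigr]\le Ct^{-1/1000}.
\]
\end{proposition}

\begin{proof}
Since $z_N=z$, a dyadic summation reduces the claim to the same bound for $z_t-z_{t'}$, where $t'=\min(2t,N)$. We may assume that $t$ is large. Put $K=t^{1/1000}$, and call a level $s\in[t,t']$ \emph{good} if
\[
W_s\le K,\qquad\cE_s(z_s)\le K,\qquad\max_{A\in\cP_s}\cc_s(A,A^c)\le t^{-1/2}.
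\]

With probability at least $1-C/K$, all levels in $[t,t']$ are good. For the first two bounds this follows from Lemma~\ref{lem:mart}, the maximal inequality and $(R)$. For the third, note that $A\in\cP_s$ is contained in a block of $\cP_t$ and is a union of blocks of $\cP_{t'}$. Hence
\[
\cc_s(A,A^c)\le (t')^{9/8}\max_{B\in\cP_t}m(B)+\sum_{B\in\cP_{t'}}\bigl(\cc_{t'}(B,B^c)-(t')^{9/8}m(B)\bigr)_+ ,
\]
and we use $(V)$ and $(C)$ with $\epsilon=1/8$.

Let $\tau$ be the supremum of the levels in $[t,t']$ that are not good, with $\tau=t$ if there are none. It remains to bound $v=z_\tau-z_{t'}$. Condition on $\cF_{t'}$. We may assume that $t'$ is good, since otherwise $v=0$. We have $v=(\frac{t'}\tau\Pi_\tau-1)z_{t'}$, and this operator has norm at most one. So $v\in H_{t'}$ and $\cE_{t'}(v)\le K$.

Fix $f$ with $|f|\le1$. By \eqref{eq:rate}, the predictable quadratic variation of $\ip f{z_s}$ grows at rate
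\[
\sum_{\{A,B\}}\cc_s(A,B)(z_s(A)-z_s(B))^2\,\frac{\ip f{g_{AB}}^2}{\cE_s(g_{AB})}
\le\cE_s(z_s)\max_{A\ne B}\frac{\|g_{AB}\|_1^2}{\cE_s(g_{AB})}.
\]
At a good level, Lemma~\ref{lem:dipole} and \eqref{eq:dipole} bound this by $CK^2(Kt^{-1/2})^{1/10}$. The time elapsed is at most $\log2$, so
\[
\bE[\ip fv^2\mid\cF_{t'}]\le\theta:=CK^3t^{-1/20}.
\]
Lemma~\ref{lem:strong}, applied in the network at level $t'$, now gives $\bE[\|v\|_1\mid\cF_{t'}]\le4K\theta^{1/16}\le C/K$.
\end{proof}

\subsection{Comparing the semigroups}

\begin{proof}[Proof of Theorem~\ref{thm:abstract}, parts (1) and (2)]
For $\alpha>0$ put $R_\alpha=\alpha\int_0^\infty e^{-\alpha h}P_h\,dh$, and define $R^t_\alpha$ in the same way. Let $u=R_\alpha f$ and $u'=R^t_\alpha f$. Both are bounded by one, and for every $v$ that is constant on blocks,
\[
\cE(u,v)=\alpha\ip{f-u}v,\qquad\cE_t(u',v)=\alpha\ip{f-u'}v .
\]
Let $z=u-\ip u1$, which satisfies $\cE(z)=\alpha\ip{f-u}{u}\le\alpha$. Take $v=u'-z_t-\ip u1$. By \eqref{eq:zt},
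\[
0\le\cE_t(v)=\alpha\ip{u-u'}{v}=\alpha\ip{u-u'}{z-z_t}-\alpha\|u-u'\|_2^2 .
\]
So $\|u-u'\|_2^2\le\min(4,2\|z-z_t\|_1)$. Proposition~\ref{prop:key}, applied to $z/\sqrt\alpha$, gives
\begin{equation}\label{eq:resolvent}
\bE\|R_\alpha f-R_\alpha^tf\|_2\le C(1+\alpha)^{1/4}t^{-1/2000}.
\end{equation}

Now take $\alpha=k/h$. Since $|e^{-y}-(1+y/k)^{-k}|\le C/k$ for $y\ge0$, both $P_h-(R_\alpha)^k$ and $P^t_h-(R^t_\alpha)^k$ have norm at most $C/k$. Moreover
\[
(R_\alpha)^kf-(R^t_\alpha)^kf=\sum_{j=0}^{k-1}(R^t_\alpha)^j\,(R_\alpha-R^t_\alpha)\,(R_\alpha)^{k-1-j}f ,
\]
and \eqref{eq:resolvent} applies to each $(R_\alpha)^{k-1-j}f$. Thus
\[
\bE\|P_hf-P^t_hf\|_2\le C/k+Ck(1+k/h)^{1/4}t^{-1/2000}.
\]
The choice $k=\lceil t^\kappa\rceil$ proves (1).

For (2), the spectral theorem and \eqref{eq:green} give $2h\Var_m(P_hf)\le\ip f{Gf}\le4W$, and we conclude by $(R)$.
\end{proof}

\subsection{The displacement estimate}

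\begin{proof}[Proof of Theorem~\ref{thm:abstract}, part (3)]
We may assume that $h$ is small. Put
\[
\eta=h^{1/2-\epsilon},\qquad M'=\frac{M+1}\kappa,\qquad t=\min(N,h^{-M'}),\qquad\epsilon'=\frac{\epsilon}{6M'} .
\]
Then $t\ge1/h$ and $t^{\epsilon'}\le h^{-\epsilon/6}$.

\medskip
{\it Step 1: The chain at level $t$.}
For each block $A$ pick a point $\zeta(A)\in\xi(A)$. By $(G)$ we may assume, at a cost $Ch^M$, that all blocks have diameter at most $t^{-1/2+\epsilon'}$. The jumps of $\zeta(Y^t)$ are then at most $b=3t^{-1/2+\epsilon'}\le3h^{1/2-\epsilon/6}$.

Call $A$ \emph{fast} if $\cc_t(A,A^c)>2t^{1+\epsilon'}m(A)$. By stationarity and $(C)$, the probability that $Y^t$ visits a fast block during $[0,1]$ is at most
\[
\bE\sum_{A\text{ fast}}\bigl(m(A)+\cc_t(A,A^c)\bigr)\le3\,\bE\sum_A\bigl(\cc_t(A,A^c)-t^{1+\epsilon'}m(A)\bigr)_+\le Ch^M .
\]

We use the forward--backward decomposition of Lyons and Zheng~\cite{LZ}. Let $Z$ be the martingale part of $\zeta(Y^t)$ on $[0,h]$, and let $\hat Z$ be that of the time-reversed process, which has the same law. At all times $s\le h$ other than jump times,
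\[
2\bigl(\zeta(Y_s^t)-\zeta(Y_0^t)\bigr)=Z_s-\hat Z_h+\hat Z_{h-s}.
\]
If no fast block is visited, each coordinate of $Z$ and $\hat Z$ has predictable quadratic variation at most $v=2t^{1+\epsilon'}b^2h\le18h^{1-\epsilon/2}$. By Freedman's inequality~\cite{Fr}, in its continuous-time form, a martingale with jumps at most $b$ reaches $a$ before this variation exceeds $v$ with probability at most $\exp(-a^2/(2v+2ab))$. Taking $a=c\eta$, we obtain
\begin{equation}\label{eq:coarse}
\bP\Bigl[\sup_{s\le h}|\zeta(Y^t_s)-\zeta(Y^t_0)|>\eta/4\Bigr]\le Ch^M .
\end{equation}
If $t=N$, then $\zeta(Y^t)=\xi(Y)$ and we are done. This covers the case $h\le2/N$.

\medskip
{\it Step 2: Transfer to $Y$.}
Suppose that $t=h^{-M'}$. Choose a smooth $\chi$ with values in $[0,1]$, equal to $1$ on the ball of radius $1/2$ and to $0$ outside the unit ball. Write $\chi(y)=\int\tilde\chi(\theta)e^{i\theta\cdot y}d\theta$, with $\tilde\chi$ integrable. With the bilinear pairing,
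\[
\bE\,\chi\Bigl(\frac{\xi(Y_h)-\xi(Y_0)}\eta\Bigr)=\int\tilde\chi(\theta)\,\bE\ip{e^{-i\theta\cdot\xi/\eta}}{P_he^{i\theta\cdot\xi/\eta}}\,d\theta .
\]
By part (1), replacing $P_h$ by $P_h^t$ costs at most $Ch^{-1}t^{-\kappa}=Ch^M$. On the left, this amounts to replacing $Y_0$ and $Y_h$ by conditionally independent uniform elements of the blocks $Y^t_0$ and $Y^t_h$. By \eqref{eq:coarse} and $(G)$, the resulting expectation is at least $1-Ch^M$.
\end{proof}

\section{Volume, geometry and resistance: conditions $(V)$, $(G)$ and $(R)$}\label{sec:VGR}

From now on we work with the branching random walk and the choices \eqref{eq:choice}. We write $\delta=t/N$ for the probability that an edge is cut. Recall that $A_1$ is the block of the root.

\subsection{Conditions $(V)$ and $(G)$}

By exchangeability and Lemma~\ref{lem:volume}, for every integer $k\ge1$,
\begin{equation}\label{eq:masses}
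\bE\sum_{A\in\cP_t}m(A)^{k+1}=\bE\,m(A_1)^k\le Ct^{-2k}.
\end{equation}
Given $\cP_t$, the blocks carry independent copies of the model with the corresponding sizes (see Section~\ref{sec:count}). So Lemma~\ref{lem:radius} gives
\[
\bE\sum_{A\in\cP_t}(\diam\xi(A))^{4(k+1)}\le C\,\bE\sum_{A\in\cP_t}m(A)^{k+1}\le Ct^{-2k}.
\]
By Markov's inequality, the probabilities in $(V)$ and $(G)$ are at most $Ct^{2-\epsilon(k+1)}$, and $k$ is arbitrary. The edges have length $n^{-1/4}=N^{-1/2}$. This proves $(V)$ and $(G)$.

\subsection{Condition $(R)$}

Let $F$ be a two-component forest of the complete graph on $V$. Under $\bE_F$, embed its two trees independently by simple random walk steps, each with its least vertex at $0$. For $y\in\Z^4$, let $x^y$ be the configuration obtained by translating $A_F$ by $y$.

\begin{lemma}
If $\Psi(A,x)\ge0$ is invariant under translations of $x$, then
\begin{equation}\label{eq:transl}
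\bE\sum_Fw_F\Psi(A_F,x)\le Nn^{2-n}\sum_F\bE_F\sum_{y\in\mathcal Y}\Psi(A_F,x^y),
\end{equation}
where $\mathcal Y$ is the set of $y$ for which the two trees occupy adjacent sites in $x^y$.
\end{lemma}

\begin{proof}
Let $\mathcal Z(x)=\sum_T\prod_{\{i,j\}\in T}p(x_i-x_j)$. The positions have law $n^{2-n}\mathcal Z(x)$, while $w_F=N\mathcal Z(x)^{-1}\prod_{\{i,j\}\in F}p(x_i-x_j)$. The factors $\mathcal Z(x)$ cancel. What remains is a sum over the configurations, taken modulo translations, whose contact graph is connected. (So equality holds in fact.)
\end{proof}

By Cayley's and Stirling's formulas, for $k\le n/2$,
\begin{equation}\label{eq:forests}
\#\{F:|A_F|=k\}\le\binom nkk^{k-2}(n-k)^{n-k-2}\le Ck^{-5/2}n^{n-2}.
\end{equation}
By Lemma~\ref{lem:radius} with $q=4$ we have $\bE_F|\mathcal Y|\le Cn$. Hence, for every $\beta>3/2$,
\begin{equation}\label{eq:R}
\bE\sum_Fw_Fm_F^{\beta}\le Cn^{3/2}\sum_{k\le n/2}k^{-5/2}(k/n)^{\beta}\le C .
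\end{equation}
By \eqref{eq:cut}, the case $\beta=7/4$ is condition $(R)$.

\section{Contact estimate, verifying condition $(C)$}\label{sec:C}

\subsection{Smoothing the contacts}

\begin{lemma}\label{lem:smooth}
For odd $s\le N$ and $t\in[1,N]$,
\[
\bE\sum_{A\ne B\in\cP_t}|I(A,B)-I_s(A,B)|\le Cnt\,(s/N)^{1/19}.
\]
\end{lemma}

\begin{proof}
Put $a=(s/N)^{1/19}$, $r=aN\ge1$ and $q=p-p_s$. Given the tree and its marks, the mean of $|q(x_i-x_j)|$ is at most $Cd(i,j)^{-2}$ by \eqref{eq:heat}. We split the pairs $(i,j)$ lying in different blocks into three classes.

\medskip
{\it Step 1: Pairs with $d(i,j)\le r$.}
A path of length $\ell$ is cut with probability at most $\delta\ell$. By \eqref{eq:sphere}, these pairs contribute at most
\begin{equation}\label{eq:short}
Cn\sum_{1\le\ell\le r}(\ell+1)\varrho_\ell\cdot\delta\ell\cdot\ell^{-2}\le Cnta .
\end{equation}

{\it Step 2: Other pairs with an endpoint in a block of mass at most $a^6$.}
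By Lemma~\ref{lem:volume}, the mean number of such pairs is at most $Cn^2ta^3$. They contribute at most $Cn^2ta^3r^{-2}=Cnta$.

\medskip
{\it Step 3: The remaining pairs.}
For distinct blocks $A,B$ of mass greater than $a^6$, let $Z_{AB}$ be the sum of $q(x_i-x_j)$ over $i\in A$ and $j\in B$ with $d(i,j)>r$. There are at most $a^{-12}$ such pairs of blocks. By Cauchy--Schwarz it is enough to prove
\begin{equation}\label{eq:second}
\bE\sum_{A,B}Z_{AB}^2\le Cn^2a^{14}.
\end{equation}

Consider two paths $[i,j]$ and $[k,l]$ of $T$, both longer than $r$. Suppose that $\alpha$ edges lie only on the first, $\beta$ only on the second, and $\gamma$ on both. The common edges form a segment. By Fourier inversion, with the notation of Section~\ref{sec:srw},
\[
\bE[q(x_i-x_j)q(x_k-x_l)\mid T]=\iint\hat q(\theta)\hat q(\eta)\,\hat p(\theta)^\alpha\hat p(\eta)^\beta\hat p(\theta\pm\eta)^\gamma\,d\theta\,d\eta .
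\]
Assume by symmetry that $\alpha\ge\beta$. Since $s$ is odd, $|\hat q(\theta)|\le\min(1,Cs\|\theta\|^2)$. Since $\max(\beta,\gamma)\ge r/2$, the integral in $\eta$ is at most $Cr^{-2}$. Integrating next in $\theta$, we bound the absolute value of the whole expression by
\[
Csr^{-2}\bigl(1+\max(\alpha,\beta)\bigr)^{-3}.
\]

If $\max(\alpha,\beta)\le\ell\le r$, the two paths overlap, and their endpoints can be matched so that each matched pair is within distance $2\ell$. The number of such quadruples is at most $2(\sum_i|\mathbb B(i,2\ell)|)^2$, where $\mathbb B$ denotes a ball of $T$. By Lemma~\ref{lem:volume} its mean is at most $Cn^2(1+\ell)^4$. Summing over dyadic $\ell\le r$, and bounding the number of other quadruples by $n^4$, we get
\[
\bE\sum_{A,B}Z_{AB}^2\le Csr^{-2}\bigl(n^2r+n^4r^{-3}\bigr)\le Cn^2\,\frac sN\,a^{-5}.
\]
This is \eqref{eq:second}.
\end{proof}

\subsection{Condition $(C)$}

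\begin{proof}[End of the proof of Proposition~\ref{prop:cond}]
Let $s$ be the largest odd integer not exceeding $\max(1,Nt^{-19(M+2)})$. Since $I_s(A,A^c)\le\sum_{i\in A}I_s(\{i\},V)$, the expectation in $(C)$ is at most
\[
\frac tn\,\bE\sum_{A\ne B}|I(A,B)-I_s(A,B)|+t\,\bE\bigl(I_s(\{1\},V)-t^\epsilon\bigr)_+ .
\]
The first term vanishes if $s=1$, and is otherwise at most $Ct^{-M}$ by Lemma~\ref{lem:smooth}. In both cases $\log(N/s)\le C(1+\log t)$. So Lemma~\ref{lem:density} bounds the second term by $Ct^{1-\epsilon(k-1)}(1+\log t)^k$, for every $k$.
\end{proof}

\subsection{Convergence of the blocks}

\begin{proof}[Proof of Proposition~\ref{prop:blocks}]
Fix $k$. The subtree of $T$ spanned by $1,\dots,k$, with lengths divided by $N$, converges in distribution to the subtree of $\fT$ spanned by $u_1,\dots,u_k$; see~\cite{Al93}. By the central limit theorem and the Poisson approximation, this holds jointly with $(\xi_i)_{i\le k}\to(\phi(u_i))_{i\le k}$ and with the partitions of $\{1,\dots,k\}$ induced by the cuts.

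We also need parities. By Section~\ref{sec:count}, a given binary shape with given positive edge lengths of sum $\ell$ has probability $(\ell+1)n^{-\ell}(n-k)!/(n-\ell-1)!$. When $\ell$ is of order $N$, adding one to the length of an edge multiplies this by $1+o(1)$. Applying this to the terminal edges, we see that the parities of $d(1,2),\dots,d(1,k)$ converge to independent fair bits, independent of the limits above. These are also the parities of the sites $x_2,\dots,x_k$.

Split $\nu_j=\nu_j^0+\nu_j^1$ according to parity. For the blocks that meet $\{1,\dots,k\}$, exchangeability shows that the integral of a bounded function against $\nu^0_j$ or $\nu^1_j$ is within $O(K^{-1/2}+k/n)$, in $L^2$, of the corresponding empirical average over the particles $k+1,\dots,k+K$. The same law of large numbers holds in $\fT$. Hence, jointly in $j$, both $\nu_j^0$ and $\nu_j^1$ converge to $\frac12\lambda|_{\mathfrak A_j}\circ\phi^{-1}$. The argument applies equally to two partitions and their intersections. The limiting masses sum to one, so the masses converge in $\ell^1$.

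Fix $\sigma\in(0,1)$ and take $s$ odd with $s/N\to\sigma$. By the local limit theorem, $np_s(y)=2g_\sigma(n^{-1/4}y)+o(1)$ uniformly over odd sites $y$, while $p_s$ vanishes on even sites. So $n^{-1}I_s(A_j,A_l)\to\cI_\sigma(\mathfrak A_j,\mathfrak A_l)$, jointly with the above. This convergence holds in $\ell^1$, because the entries are at most $C\sigma^{-2}m(A_j)m(A_l)$.

Lemma~\ref{lem:smooth} and Fatou's lemma now give $\bE\sum|\cI_\sigma-\cI_{\sigma'}|\le Ct\max(\sigma,\sigma')^{1/19}$, which proves \eqref{eq:ilt}. Since Lemma~\ref{lem:smooth} is uniform in $n$, we may let $\sigma\to0$ in the convergence of the arrays.
\end{proof}

\subsection{The law of large numbers for the degrees}

\begin{proof}[Proof of Proposition~\ref{prop:clock}]
The $L^4$ bound is Lemma~\ref{lem:density} with $s=1$. By \eqref{eq:sphere} and \eqref{eq:Lambda},
\begin{equation}\label{eq:meandeg}
\bE D(1)=\sum_{\ell\ge1}(\ell+1)\varrho_\ell\,p_{\ell+1}(0)=2\Lambda(1)=\frac2{\pi^2}\log n+O(1).
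\end{equation}

We first show that
\begin{equation}\label{eq:lln}
\frac{I(V,V)}{n\log n}\longrightarrow\frac2{\pi^2}\qquad\text{in }L^1 .
\end{equation}
Cut at level $t=\log n$, and let $S=(n\log n)^{-1}\sum_AI(A,A)$. Given $\cP_t$ the summands are independent. By Lemma~\ref{lem:density} the conditional variance of $S$ is at most $C\sum_Am(A)^2$, which tends to $0$ by \eqref{eq:masses}. By Lemma~\ref{lem:volume}, the blocks of mass at most $t^{-3}$ have mean total mass $O(t^{-1/2})$. All other blocks satisfy $\log|A|\sim\log n$. So, by \eqref{eq:meandeg}, the conditional mean of $S$ tends to $2/\pi^2$ in probability.

Thus the nonnegative variable in \eqref{eq:lln} is at least $2/\pi^2-o(1)$ in probability. Its mean tends to $2/\pi^2$, and \eqref{eq:lln} follows.

Now fix $t$. We have
\[
\sum_A|\ip\Phi{\one_A}|\le\sum_A\Bigl|\frac{\pi^2I(A,A)}{2n\log n}-m(A)\Bigr|+\frac{\pi^2}{2n\log n}\sum_{A\ne B}I(A,B).
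\]
Summing over all $\ell$ in \eqref{eq:short} gives $\bE\sum_{A\ne B}I(A,B)\le Cnt$, so the last term is negligible. In the first sum, condition on $\cP_t$ and fix $b>0$. The blocks of mass greater than $b$ contribute $o(1)$ in mean, by \eqref{eq:lln} applied to each of them. The others contribute at most $Ct\sqrt b$, by \eqref{eq:meandeg} and Lemma~\ref{lem:volume}. It remains to let $b\to0$.
\end{proof}

\section{The mean square displacement}\label{sec:msd}

The idea is to smooth the local drift of the walk and to use \eqref{eq:transl} to control the potential of the smoothed drift. For $\R^4$-valued functions, inner products and energies are summed over the coordinates.

\subsection{Smoothed drifts}

For $s\ge1$ put
\[
k_s(y)=\frac ys\,p_s(y),\qquad b_s(i)=n^{1/4}\sum_{j\in V}k_s(x_i-x_j).
\]
The kernel $k_s$ is odd, so $b_s$ has mean zero and
\begin{equation}\label{eq:flux}
\ip{b_s}{\psi_F}=n^{-3/4}\sum_{i\in A_F,\ j\notin A_F}k_s(x_i-x_j).
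\end{equation}
The generator of $Y$ sends $\xi$ to $-b_1$. Hence $Gb_1=\xi-\ip\xi1$.

We have $\hat k_s=-i\hat p^{\,s-1}\nabla\hat p$. Since $\Delta\hat p=-\hat p$, an integration by parts gives
\begin{equation}\label{eq:ibp}
\int|\nabla\hat p|^2\,\hat p^{\,j-2}\,d\theta=\frac{p_j(0)}{j-1},\qquad j\ge2 .
\end{equation}
The function $\Lambda(s)=\frac2{\pi^2}\log(N/s)+O(1)$ below is defined in \eqref{eq:Lambda}.

\begin{lemma}\label{lem:drift}
Let $s\le N$ be odd and let $0<\gamma<1/2$. Then
\begin{gather}
\bE\ip{b_s}\xi=\Lambda(s),\qquad\bE\ip{b_s}{Gb_s}\le\Lambda(2s-1),\label{eq:d1}\\
\bE\|b_s\|_2^2\le C\frac Ns\Bigl(1+\log\frac Ns\Bigr)^2,\qquad\bE\|Gb_1-Gb_s\|_1\le C\Bigl(\frac sN\Bigr)^\gamma.\label{eq:d2}
\end{gather}
\end{lemma}

\begin{proof}
By antisymmetry, $\ip{b_s}\xi=\frac1{2n}\sum_{i,j}k_s(x_i-x_j)\cdot(x_i-x_j)$. By \eqref{eq:sphere} its mean is
\[
\frac12\sum_{\ell\ge1}(\ell+1)\varrho_\ell\,\ell\sum_yk_s(y)\cdot k_\ell(y),
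\]
which equals $\Lambda(s)$ by Parseval's identity and \eqref{eq:ibp}. The bound on $\bE\|b_s\|_2^2$ is Lemma~\ref{lem:density} for the kernel $\sqrt s\,|k_s|$.

For a component $A$ of a forest $F$ put
\[
S_A(\theta)=\bE_F\Bigl|\sum_{j\in A}e^{i\theta\cdot x_j}\Bigr|^2=\sum_{j,j'\in A}\hat p(\theta)^{d_F(j,j')},
\]
where $d_F$ is the distance in $F$. Use \eqref{eq:green}, \eqref{eq:flux} and \eqref{eq:transl}, extend the sum over $y$ to all of $\Z^4$, and apply Parseval's identity. This gives
\begin{equation}\label{eq:parseval}
\bE\ip{b_s}{Gb_s}\le\int|\hat k_s|^2\;n^{1-n}\sum_FS_{A_F}S_{A_F^c}\,d\theta .
\end{equation}

The sum over $F$ counts forests with a directed path marked in each component. There are $\ell\,n^{\ell+1}\varrho_\ell$ ordered pairs of disjoint directed paths with $\ell+1$ vertices in total. Each pair extends to $(\ell+1)n^{n-\ell-2}$ two-component forests that separate the paths. Every marked forest arises twice. Therefore
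\[
n^{1-n}\sum_FS_{A_F}S_{A_F^c}=\frac12\sum_{\ell\ge1}\ell(\ell+1)\varrho_\ell\,\hat p^{\,\ell-1}.
\]
By \eqref{eq:ibp}, the right side of \eqref{eq:parseval} equals $\Lambda(2s-1)$.

For the last estimate, \eqref{eq:green} and Cauchy--Schwarz give
\[
\bigl(\bE\|Gb_1-Gb_s\|_1\bigr)^2\le4\,\Bigl(\bE\sum_Fw_Fm_F^{2-\gamma}\Bigr)\Bigl(\bE\sum_Fw_Fm_F^\gamma\,|\ip{b_1-b_s}{\psi_F}|^2\Bigr).
\]
The first factor is bounded by \eqref{eq:R}. We treat the second as in \eqref{eq:parseval}. By \eqref{eq:sphere} and \eqref{eq:fourier}, the average of $S_A$ over the trees on a set of size $k$ is at most $\min(k^2,Ck\|\theta\|^{-4})$. With \eqref{eq:forests}, this gives
\begin{align*}
n^{1-n}\sum_Fm_F^\gamma S_{A_F}S_{A_F^c}&\le Cn^{-\gamma}\|\theta\|^{-4}\sum_{k\ge1}k^{\gamma-5/2}\min(k^2,k\|\theta\|^{-4})\\
&\le Cn^{-\gamma}\|\theta\|^{-6-4\gamma}.
\end{align*}
Also $|\hat k_1-\hat k_s|\le C\|\theta\|\min(1,s\|\theta\|^2)$. So the second factor is at most
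\[
Cn^{-\gamma}\int\|\theta\|^{-4-4\gamma}\min(1,s\|\theta\|^2)^2\,d\theta\le C(s/N)^{2\gamma}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:msd}}

Fix small $h$ and $\epsilon$, and write $\Delta_hu=u(Y_h)-u(Y_0)$. By Lemma~\ref{lem:radius}, $\Delta_h\xi$ has bounded moments of all orders. So $\bE|\Delta_h\xi|^2\to\bE|\cX_h-\cX_0|^2$ as $n\to\infty$.

\medskip
{\it Step 1: The lower bound.}
For $y>0$ we have $(1-e^{-hy})/h\ge(y^{-1}+h)^{-1}$. Expanding in eigenfunctions and completing the square, we get
\[
\frac{\bE|\Delta_h\xi|^2}{2h}=\frac1h\,\bE\ip\xi{\xi-P_h\xi}\ge\bE\Bigl[2\ip{b_s}\xi-\ip{b_s}{Gb_s}-h\|b_s\|_2^2\Bigr].
\]
Take $s/N\to h^{1-\epsilon}$. Lemma~\ref{lem:drift} yields
\[
\bE|\cX_h-\cX_0|^2\ge\frac4{\pi^2}(1-\epsilon)\,h\log\frac1h-Ch .
\]

{\it Step 2: The upper bound.}
Let $\eta=h^{1/2-\epsilon}$. By Theorem~\ref{thm:abstract}(3) and the moment bound, $\bE[|\Delta_h\xi|^2;\,|\Delta_h\xi|>\eta]\le Ch$.

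Take $s/N\to h^{1+4\epsilon}$, and choose $\gamma<1/2$ with $\gamma(1+4\epsilon)\ge\frac12+\epsilon$. Put $u=Gb_s$ and $v=Gb_1-Gb_s$, so that $\Delta_h\xi=\Delta_hu+\Delta_hv$. For large $n$, Lemma~\ref{lem:drift} gives
\[
\bE|\Delta_hu|^2\le2h\,\bE\,\cE(u)\le2h\Lambda(2s-1),\qquad\bE(|\Delta_hv|\wedge\eta)^2\le2\eta\,\bE\|v\|_1\le Ch .
\]
Since $|\Delta_h\xi|\wedge\eta\le|\Delta_hu|+(|\Delta_hv|\wedge\eta)$, we conclude that
\[
\bigl(\bE|\cX_h-\cX_0|^2\bigr)^{1/2}\le\Bigl(\frac4{\pi^2}(1+4\epsilon)\,h\log\frac1h\Bigr)^{1/2}+C\sqrt h .
\]
The constants depend only on $\epsilon$. Letting $h\to0$ and then $\epsilon\to0$ proves the theorem.\qed

\appendix

\section{Basic estimates on branching random walks}

\subsection{Simple random walk}\label{sec:srw}

We use the local limit theorem and the following standard bounds~\cite{LL}:
\begin{equation}\label{eq:heat}
p_k(y)\le Ck^{-2}e^{-c|y|^2/k},\qquad p_k(0)=\frac8{\pi^2k^2}\bigl(1+O(1/k)\bigr)\quad\text{for even }k .
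\end{equation}
Let $\hat f(\theta)=\sum_yf(y)e^{i\theta\cdot y}$, so that $\hat p(\theta)=\frac14\sum_j\cos\theta_j$. In Sections~\ref{sec:C} and~\ref{sec:msd}, integrals in $\theta$ are over the torus with its uniform probability measure. Let $\|\theta\|$ be the distance in the torus from $\theta$ to $\{0,(\pi,\pi,\pi,\pi)\}$. Then
\begin{equation}\label{eq:fourier}
c\|\theta\|^2\le1-|\hat p(\theta)|\le C\|\theta\|^2,\qquad|\nabla\hat p(\theta)|\le C\|\theta\| .
\end{equation}

\subsection{Counting trees}\label{sec:count}

We need two forms of Cayley's formula. There are $kn^{n-k-1}$ forests on $V$ with $k$ trees and $k$ prescribed roots. A spanning forest with components of sizes $n_1,\dots,n_b$ is contained in $n^{b-2}\prod n_j$ trees.

By the second formula, the probability that the uncut edges form a given forest depends only on the sizes of its components. So, given $\cP_t$, the trees on the blocks are independent and uniform, and their increments are independent simple random walk steps.

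Put
\[
\varrho_\ell=\prod_{j=1}^\ell(1-j/n)_+\le e^{-\ell^2/2n}\le Ce^{-\ell/N}.
\]
A given tree with $\ell$ edges and vertices in $V$ is contained in $T$ with probability $(\ell+1)n^{-\ell}$. So, for any abstract rooted tree with $\ell$ edges, the mean number of its embeddings in $T$ that send the root to $1$ is $(\ell+1)\varrho_\ell$. In particular,
\begin{equation}\label{eq:sphere}
\bE\,\#\{j:d(1,j)=\ell\}=(\ell+1)\varrho_\ell .
\end{equation}

The subtree spanned by $1,j_1,\dots,j_k$ can be described by a planted binary shape with $k$ labelled leaves, together with lengths $\ell_e\ge0$ for its $2k-1$ edges. There are finitely many shapes. By the above, the mean number of $k$-tuples with a given shape and given lengths is at most
\begin{equation}\label{eq:diagram}
(1+\ell)\varrho_\ell,\qquad\text{where }\ell=\textstyle\sum_e\ell_e .
\end{equation}

Finally, for integers $1\le s\le2N$,
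\begin{equation}\label{eq:Lambda}
\Lambda(s):=\frac12\sum_{\ell\ge1}\ell(\ell+1)\varrho_\ell\,\frac{p_{\ell+s}(0)}{\ell+s-1}=\frac2{\pi^2}\log\frac Ns+O(1).
\end{equation}
Indeed, the terms with $\ell\le s$ or $\ell\ge N$ contribute $O(1)$. In between, by \eqref{eq:heat}, every other term vanishes and the rest contribute $\frac4{\pi^2\ell}(1+O(s/\ell)+O(\ell^2/n))$ each.

\subsection{Volumes}

\begin{lemma}\label{lem:volume}
For integers $k\ge1$ and for $r\ge0$, $b>0$ and $t\in[1,N]$,
\[
\bE\,m(A_1)^k\le Ct^{-2k},\quad\bE|\mathbb B(1,r)|^2\le C(1+r)^4,\quad\bP[m(A_1)\le b]\le Ct\sqrt b .
\]
\end{lemma}

\begin{proof}
A subtree with $\ell$ edges is uncut with probability $(1-\delta)^\ell$. Multiplying \eqref{eq:diagram} by this and summing over the $2k-1$ lengths gives $\bE|A_1|^k\le C\delta^{-2k}$, which is the first bound. For the second, sum \eqref{eq:diagram} over three lengths that are each at most $r$.

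For the third we may assume $b\le1/2$. Let $j\le n/2$. Given that $T$ contains a fixed tree with $j$ vertices, the Pr\"ufer code shows that the number of edges leaving it is $1+\mathrm{Bin}(n-j-1,j/n)$. With $y=(1-\delta)j/n$, it follows that
\[
\bP[|A_1|=j]=\frac\delta{1-y}\binom{n-1}{j-1}y^{j-1}(1-y)^{n-j}\le C\delta j^{-1/2}.
\]
Here we maximized the binomial probability over $y$ and used Stirling's formula. Now sum over $j\le bn$.
\end{proof}

\subsection{The diameter}

The following bound is classical. We include a short proof.

\begin{lemma}\label{lem:radius}
For every $q\ge1$, \ $\bE\max_{i,j}|x_i-x_j|^q\le Cn^{q/4}$.
\end{lemma}

\begin{proof}
We may take $q>4$. By Aldous's construction~\cite{Al90}, up to relabelling, $T$ is obtained by giving each $v\ge2$ the parent $\min(Z_v,v-1)$, where the $Z_v$ are independent and uniform on $V$.

Let $n_0=1$ and $n_j=2^j\lceil N\rceil$ for $j\ge1$. Call $V\cap(n_j,n_{j+1}]$ the $j$-th layer. For $v$ in this layer, consider the path to $v$ from its closest ancestor in $[1,n_j]$, and let $M_v$ be the largest displacement along this path. For $j=0$ the path has length at most $n_1$. For $j\ge1$ its length is dominated by a geometric variable of mean $n/n_j$. By Doob's inequality, $\bE M_v^q\le C(2^{-j}N)^{q/2}$.

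The maximum of $M_v$ over the layer is attained at its last vertex or at some $v$ with $Z_{v+1}<v$. The latter event is independent of $M_v$ and has probability at most $n_{j+1}/n$. So the $q$-th moment of this maximum is at most $C4^j(2^{-j}N)^{q/2}$. The $q$-th roots of these bounds have sum at most $CN^{1/2}$, and the lemma follows from Minkowski's inequality.
\end{proof}

\subsection{The local density}

The next lemma is a discrete analogue of the moment estimates of Le Gall and Merle~\cite{LGM}.

\begin{lemma}\label{lem:density}
Let $1\le s\le N$ and $L=1+\log(N/s)$. If $0\le f(y)\le C_0s^{-2}e^{-c_0|y|^2/s}$, then for each integer $k\ge1$,
\[
\bE\Bigl(\sum_{j\in V}f(x_j)\Bigr)^k\le C(k,c_0,C_0)\,L^k .
\]
\end{lemma}

\begin{proof}
Let
\[
\Gamma=\sum_{\ell\ge0}e^{-\ell/N}p_\ell,\qquad u_s(y)=(s+|y|^2)^{-1}(1+|y|^2/N)^{-2}.
\]
Summing the Gaussian bound \eqref{eq:heat} gives $\Gamma\le Cu_1$ and $\Gamma*f\le Cu_s$. We claim that
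\begin{equation}\label{eq:conv}
\Gamma*u_s\le CL,\qquad\Gamma*(u_s^2)\le CLu_s .
\end{equation}

Both $u_1$ and $u_s$ are radially decreasing, so $u_1*u_s\le2\sum_zu_1(z)u_s(z)\le CL$. For the second bound, fix $y$ and put $\rho^2=s+|y|^2$. Where $|y-z|\ge\rho/2$ we have $u_1(y-z)\le Cu_s(y)$, and $\sum_zu_s(z)^2\le CL$. Where $|y-z|<\rho/2$ we have $u_s(z)\le Cu_s(y)$, and the sum of $u_1(y-z)$ over these $z$ is at most $C\rho^2\le C/u_s(y)$. This proves \eqref{eq:conv}.

In \eqref{eq:diagram}, bound $(1+\ell)\varrho_\ell$ by $C\sum_e(1+\ell_e)e^{-\ell/N}$, and note that $\sum_\ell(1+\ell)e^{-\ell/N}p_\ell=\Gamma*\Gamma$. The $k$-th moment is then at most a constant times a finite sum of tree diagrams rooted at $0$. Each diagram has $f$ at its leaves, $\Gamma*\Gamma$ on one marked edge, and $\Gamma$ on all other edges.

View a subdiagram with $j$ leaves as a function of the position of its root. By \eqref{eq:conv} and induction on $j$, it is at most $CL^{j-1}u_s$ if it does not contain the marked edge, and at most $CL^j$ if it does.
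\end{proof}

\section*{Glossary of notations}

\begin{center}
\begin{tabular}{ll}
$T$, $x_i$, $\omega_n$ & genealogy, positions, contact graph\\
$X$, $Y$, $\cX$ & discrete walk, continuous-time walk, limiting diffusion\\
$I$, $I_s$, $\cI$ & contacts, smoothed contacts, intersection local time\\
$N$, $t$, $\delta$ & $n^{1/2}$, level, probability $t/N$ of a cut\\
$\cP_t$, $\cc_t$, $\cE_t$ & blocks, conductances and energy at level $t$\\
$P_h$, $P^t_h$, $\sP_h$, $\sP_h^t$ & discrete and continuum semigroups\\
$w_F$, $m_F$, $\psi_F$ & weight, mass and centred indicator of a forest\\
$G$, $W$ & Green operator, $\sum_Fw_Fm_F^{7/4}$
\end{tabular}
\end{center}

\end{document}
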